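\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,url}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemm}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
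\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ppi}{\boldsymbol{\pi}}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\setcounter{tocdepth}{1}

\title[Independence of zeros over a fixed function field]{Independence of zeros of Rankin--Selberg $L$-functions over a fixed function field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a curve of genus at least $2$ over $\Fq$. Let $\sigma_1,\dots,\sigma_b$ be absolutely cuspidal automorphic representations over $F$, of arbitrary ranks and levels and pairwise inertially inequivalent. We let $\pi$ run through the everywhere unramified cuspidal representations of $GL_n$, without weights, and let $n$ tend to infinity while $F$ stays fixed. We prove that for almost all $\pi$ the zeros of the functions $L(s,\pi\times\sigma_i)$ have the joint local statistics of independent sine processes. There is no restriction on Fourier supports and no hypothesis on $q$. The same law holds for the low-lying zeros when $\pi$ has trivial central character, so almost all the central values are non-zero. The proof rests on an exact orthogonality relation for Poincar\'e series, valid far beyond the conductor, and on the count of cusp forms by indecomposable bundles.
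\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Throughout, $X$ is a geometrically connected smooth projective curve of genus $g\geq 2$ over $\Fq$, and $F$ is its function field. Up to twist, $GL_n$ has finitely many everywhere unramified cuspidal representations over $F$. The absolutely cuspidal ones correspond to the irreducible $\ell$-adic local systems of rank $n$ on $X\otimes\overline{\mathbb F}_q$ that are fixed by Frobenius. Drinfeld \cite{Drinfeld} counted them for $n=2$. Yu \cite{Yu}, proving a conjecture of Deligne \cite{Deligne}, counted them for every $n$ in terms of Higgs bundles, or equivalently of indecomposable vector bundles, whose number was found by Schiffmann \cite{Schiffmann} and Mellit \cite{Mellit}. We regard this finite set as a family and study the zeros of its $L$-functions.

Since Montgomery \cite{Montgomery}, the zeros of a primitive $L$-function are expected to be spaced like the eigenvalues of a large random unitary matrix. The zeros of distinct primitive $L$-functions are moreover expected to be statistically independent \cite{BL,RS}. Over number fields, Rudnick--Sarnak \cite{RS} and Liu--Ye \cite{LY} confirm these predictions for test functions of restricted Fourier support. Over function fields, Katz and Sarnak \cite{KS1} prove the first prediction in many families by letting $q$ tend to infinity. The closest result to ours is Sawin's theorem \cite{Sawin1} that the twists of several cuspidal representations by a common random character have independent unitary Frobenius classes, again as $q\to\infty$.

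Katz and Sarnak expect the limit in $q$ to be unnecessary \cite{KS2}, and the case of fixed $q$ is posed as a problem in \cite{AIM}. The results in the literature on the scale of the mean spacing at fixed $q$, as far as we know them, restrict the Fourier support; see for example \cite{ERR,AMPT}. Homological stability \cite{BDPW,MPPRW,Wang} gives ranges that grow with $q$ but are bounded for each $q$. Recently Koymans, Pagano and Shusterman \cite{KPS} obtained one consequence of the conjectures, the non-vanishing of almost all central values, for imaginary quadratic characters of $\Fq(T)$ with $q\equiv1\bmod 8$. Their method is $2$-adic.

We prove both predictions, with the curve and $q$ fixed, for the $L$-functions $L(s,\pi\times\sigma_i)$. Here the $\sigma_i$ are fixed and $\pi$ runs through the above family, with $n\to\infty$.

\subsection{Main results}
\subsubsection{}
Cuspidal representations are taken to be unitary. For $z\in\mathbb C^\times$, let $\sigma_z$ be the twist of $\sigma$ that multiplies the Satake parameters at $v$ by $z^{\deg v}$. We call $\sigma$ and $\sigma_z$ inertially equivalent. Let $t(\sigma)$ be the number of $z$ with $\sigma_z\cong\sigma$. It divides the rank of $\sigma$, and $\sigma$ is called absolutely cuspidal if $t(\sigma)=1$. We put
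\[\rho(\sigma)=(2g-2)\rk\sigma+\deg(\text{conductor of }\sigma).\]
Let $\cA_n$ be the set of inertial classes of everywhere unramified cuspidal representations of $GL_n$ over $F$.

Fix absolutely cuspidal representations $\sigma_1,\dots,\sigma_b$, of any ranks and levels, no two of them inertially equivalent, and write $\rho_i=\rho(\sigma_i)$. For instance, one may take the trivial character and the representations attached to non-isotrivial elliptic curves that are pairwise non-isogenous over $F\otimes\overline{\mathbb F}_q$. If $\pi$ is everywhere unramified and cuspidal of rank $n>\max_i\rk\sigma_i$, then
\[L(s,\pi\times\sigma_i)=\det(1-q^{1/2-s}\Theta_{\pi,i}),\qquad \Theta_{\pi,i}\in U(n\rho_i).\]
Write $\ppi=3.14\ldots$. Let $\xi_{\pi,i}$ be the point measure on $\mathbb R$ formed by the numbers $n\gamma\log q/2\ppi$, where $\gamma$ runs through the imaginary parts of the zeros, with multiplicity. It has period $n$ and mean density $\rho_i$. Put $\xi_\pi=(\xi_{\pi,1},\dots,\xi_{\pi,b})$, and let $\xi_\pi+x$ be its translate by $x\in\mathbb R$. A unitary twist of $\pi$ replaces $\xi_\pi$ by a translate.

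The sine process of density $\rho$ is the determinantal process with kernel
\[K_\rho(x,y)=\frac{\sin\ppi\rho(x-y)}{\ppi(x-y)}.\]
Let $\xi_\infty$ be a $b$-tuple of \emph{independent} sine processes of densities $\rho_1,\dots,\rho_b$. Point measures carry the vague topology.

\begin{theorem}\label{main}
Let $\Phi$ be a bounded measurable function on $b$-tuples of point measures that is almost surely continuous at $\xi_\infty$. Then
\[\lim_{n\to\infty}\frac1{|\cA_n|}\sum_{\pi\in\cA_n}\Big|\frac1n\int_0^n\Phi(\xi_\pi+x)\,\d x-\EE\,\Phi(\xi_\infty)\Big|=0.\]
\end{theorem}

The absolute value is inside the sum, so this is a statement about almost every individual $\pi$.

\begin{coro}\label{corr}
Let $\pi$ be uniformly distributed in $\cA_n$. The following limits hold in probability as $n\to\infty$.
\begin{enumerate}
\item Let $\phi\in C_c(\mathbb R^k)$ and $i_1,\dots,i_k\in\{1,\dots,b\}$. With the sum taken over tuples of distinct zeros $x_a\in\xi_{\pi,i_a}$ (zeros being labelled by their $L$-function and listed with multiplicity),
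\[\frac1n\int_0^n\sum\phi(x_1+x,\dots,x_k+x)\,\d x\longrightarrow\int_{\mathbb R^k}\phi(y)\prod_{i=1}^b\det\big(K_{\rho_i}(y_a,y_{a'})\big)_{i_a=i_{a'}=i}\,\d y .\]
\item For each $i$, the Kolmogorov distance between the distribution of the normalized consecutive spacings of the zeros of $L(s,\pi\times\sigma_i)$ and the GUE spacing distribution tends to $0$.
\end{enumerate}
\end{coro}

\subsubsection{}
To speak of low-lying zeros we have to fix the twist. Let $\cA_n^0$ be the finite set of everywhere unramified cuspidal representations of $GL_n$ with trivial central character.

\begin{theorem}\label{low}
If $\pi$ is uniformly distributed in $\cA_n^0$, then $\xi_\pi$ converges in law to $\xi_\infty$. In particular, the proportion of $\pi\in\cA_n^0$ with $\prod_iL(\frac12,\pi\times\sigma_i)\neq0$ tends to $1$.
\end{theorem}

The proofs need the size of the family. Yu's theorem gives the main term $q^{(g-1)n^2+1}$ when $q\to\infty$. In the rank aspect the answer is as follows.

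\begin{theorem}\label{count}
Let $h=|\Pic^0_X(\Fq)|$ and $c_X=hq^{1-g}\prod_{k\geq2}\zeta_X(k)$. Then $|\cA_n|\sim c_X\,q^{(g-1)n^2}$ as $n\to\infty$. The same holds for the number of absolutely cuspidal classes.
\end{theorem}

\begin{remark}
The degree of our $L$-functions grows in proportion to the logarithm of their conductor, and the method depends on this. We claim nothing for families of bounded degree, such as that of quadratic characters, and we give no rate of convergence.
\end{remark}

\subsection{The method}
We first work with the harmonic weights of the Kuznetsov formula. Removing the support restriction means computing $\|\cP(f)\|$, where $\cP(f)$ is the Poincar\'e series attached to a Hecke operator $f$ of degree $Cn$ with $C$ arbitrarily large. Off-diagonal terms are present in this range, and they produce the sine kernel. We do not evaluate them. Using Harder--Narasimhan filtrations, we show that they vanish as soon as $f$ satisfies linear conditions coming from finitely many cuspidal representations of bounded rank and conductor (Theorem \ref{geometric}). The Riemann hypothesis allows us to approximate the statistics of the zeros by such $f$, and a large sieve inequality controls the error. The count of vector bundles enters twice. It bounds the continuous spectrum, and its exact constant removes the harmonic weights.

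Several ideas come from earlier work. Poincar\'e series on bundles with a section underlie the construction of Drinfeld and Laumon; see \cite{FGV}. The partial constant term in Section \ref{Sgeom} is modelled on the integrals of \cite{JPSS2}. The special role of small conductors recalls the asymptotic large sieve \cite{CIS}. Schur functions are used as in \cite{DS} and \cite{Sawin2}. Harmonic weights were removed in another setting, by other means, in \cite{KM}.

\section{Notation}
The letter $B$ denotes a constant independent of $n$, which may change from line to line.

$\bullet$ $\AAA,\cO,q_v,\Omega,\kappa$. These are the ad\`eles of $F$, the integral ad\`eles, the size of the residue field at a place $v$, the canonical bundle, and its degree $\kappa=2g-2\geq2$.

$\bullet$ \emph{Lattices.} Let $V=F^n$, with basis $\varepsilon_1,\dots,\varepsilon_n$. A lattice in $V$ is a vector bundle with generic fibre $V$, that is, an element of $GL_n(\AAA)/GL_n(\cO)$. We give $GL_n(\cO)$ volume $1$, so a bundle has mass $1/|\mathrm{Aut}|$. For a unipotent group $Y$, the quotient $[Y]=Y(F)\backslash Y(\AAA)$ has volume $1$.

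$\bullet$ \emph{Slopes.} The Harder--Narasimhan slopes of a bundle, with multiplicity, are $\mu_1\geq\dots\geq\mu_n$. The bundle is \emph{gapless} if $\mu_i-\mu_{i+1}\leq\kappa$ for all $i$. Let $V'\subseteq V''\subseteq V$ cut out subbundles $\cF'\subseteq\cF''$ of a lattice $\cF$, and let $y\in Y=\Hom(V/V'',V')$ act on $V$ by $1+y$. The quotient of $[Y]$ by the stabilizer of $\cF$ is $\Ext^1(\cF/\cF'',\cF')$. By Serre duality, every $Y(F)$-invariant function $\Psi$ on lattices therefore satisfies
\begin{equation}\label{gap}
\Psi(\cF)=\int_{[Y]}\Psi(y\cF)\,\d y\qquad\text{if }\ \mu_{\min}(\cF')>\mu_{\max}(\cF/\cF'')+\kappa .
\end{equation}
In particular, unramified cusp forms are supported on gapless bundles.

$\bullet$ \emph{$L$-functions.} We write $L(s,\cdot)=\sL(q^{-s},\cdot)$. By Lafforgue \cite[Ch.~VI]{Laf2} and Deligne \cite{Weil2}, cuspidal representations are tempered at all places, and
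\begin{equation}\label{RH}
\sL(u,\sigma\times\sigma'^\vee)=\frac{\det(1-q^{1/2}u\Theta)}{\prod_{z:\,\sigma\cong\sigma'_z}(1-zu)(1-qzu)}
\end{equation}
with $\Theta$ unitary. If $\sigma$ is everywhere unramified, the size of $\Theta$ is $\rk(\sigma)\rho(\sigma')$ plus twice the number of such $z$. We put $R(\pi)=\lim_{u\to1/q}(1-qu)\sL(u,\pi\times\pi^\vee)$.

$\bullet$ $\Lambda,\bH$. Let $\Lambda$ be the algebra of symmetric functions over $\mathbb C$, with its Hall inner product \cite[Ch.~I]{Mac}, and let $\bH=\bigotimes_v\Lambda$. The elementary functions and power sums of the factor $v$ are $e_{v,k}$ and $p_{v,k}$, of degree $k\deg v$. The part of degree $d$ is $\bH_d$. The products $s_A$ of Schur functions, indexed by families of partitions $A=(A_v)$ that are almost all empty, form an orthonormal basis. The $i$-th row of $A$ is the divisor $A_i=\sum_vA_{v,i}\,v$.

We have $\langle f,f'\rangle=\EE f\overline{f'}$ when the $p_{v,k}/\sqrt k$ are independent standard complex Gaussians. Thus $\bH$ is the symmetric Fock space on its \emph{linear} elements, the linear combinations of the $p_{v,k}$. We use two elementary properties of Fock spaces, restricted to degrees at most $d$.
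\begin{enumerate}
\item[(F1)] Multiplication by a linear element $\eta$ of degree $j$ has norm at most $\|\eta\|\sqrt{d/j}$.
\item[(F2)] Let $T,T'$ be maps of norm at most $a$, with $a\geq1$, between spaces of linear elements. The induced algebra homomorphisms have norm at most $a^d$, and their difference has norm at most $da^d\|T-T'\|$.
\end{enumerate}

$\bullet$ \emph{Hecke operators.} The algebra $\bH$ acts on functions on lattices of rank $n$ by
\[(e_{v,i}\Psi)(\cF)=q_v^{-i(n-i)/2}\sum_{\cF_1}\Psi(\cF_1),\]
where $\cF(-v)\subseteq\cF_1\subseteq\cF$ and $\cF/\cF_1$ has length $i$. The value of $f\in\bH$ at the Satake parameters of $\tau$ is written $f(\tau)$. At a ramified place, $p_{v,k}(\tau)$ means the power sum of the inverse roots of the local $L$-factor.

Let $\Delta$ be the coproduct for which the $p_{v,k}$ are primitive. For $f\in\bH_d$, let $\Delta_ef$ be the component of $\Delta f$ in $\bH_e\otimes\bH_{d-e}$, and let $f_{\tau,e}$ be the result of evaluating its first factor at $\tau$. If $s_A^\perp$ is the adjoint of multiplication by $s_A$, then
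\begin{equation}\label{coprod}
f_{\tau,e}=\sum_{\deg A=e}s_A(\tau)\,s_A^\perp f,\qquad f(\pi\boxplus\tau)=\sum_ef_{\tau,e}(\pi).
\end{equation}

\section{Poincar\'e series and the large sieve}
\subsection{Bundles with a section}
Fix a non-zero rational $1$-form $\omega$ and a non-trivial character $\psi_0$ of $\Fq$. Let $N\subseteq GL_n$ be the upper unitriangular group, and let $\psi(u)=\psi_0(\sum_i\mathrm{Res}(u_{i,i+1}\omega))$, a character of $[N]$.

The standard flag of $V$ induces a flag $(\cF_i)$ on any lattice $\cF$. The map $\omega^{n-i}\mapsto\varepsilon_i$ identifies $\cF_i/\cF_{i-1}$ with $\Omega^{n-i}(D_i)$ for some divisor $D_i$. If $A$ has at most $n$ rows, let
\[\cF_A=\bigoplus_{i=1}^n\Omega^{n-i}(A_{n+1-i}),\qquad \deg\cF_A=d_0+\deg A,\qquad d_0=\kappa\tbinom n2 .\]
Let $W_A$ be the $(N(\AAA),\psi)$-equivariant function on lattices that is supported on $N(\AAA)\cF_A$, is positive at $\cF_A$, and has norm $1$ on $N(F)\backslash GL_n(\AAA)$. Up to a factor depending only on $n$,
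\begin{equation}\label{WA}
W_A(\cF_A)=q^{\frac12\sum_i(n+1-2i)\deg A_{n+1-i}}.
\end{equation}
Put $W_A=0$ if $A$ has more than $n$ rows. The formula of Shintani and Casselman--Shalika \cite{Shintani,CS} says that $s_AW_\emptyset=W_A$.

Let $P$ be the stabilizer of $\bs=\varepsilon_1$. A lattice modulo $P(F)$ is a bundle $\cF$ with a non-zero rational map $\bs:\Omega^{n-1}\to\cF$, and $D_1$ is the divisor of $\bs$. Define
\[U_n(f)=\sum_{\gamma\in N(F)\backslash P(F)}(fW_\emptyset)(\gamma\,\cdot\,)=fU_n(1).\]
It is supported on finitely many pairs $(\cF,\bs)$, and $\bs$ is regular for each of them.

Call a $P(F)$-invariant function on lattices \emph{$\bs$-cuspidal} if its average over $[\Hom(V/V',V')]$ vanishes for every proper subspace $V'$ containing $\bs$. The next lemma is standard.

\begin{lemm}\label{mirabolic}
The functions $U_n(s_A)$, for $A$ with at most $n$ rows, are $\bs$-cuspidal and orthonormal on $P(F)\backslash GL_n(\AAA)$. The restriction of an unramified cusp form to the pairs with $\bs$ regular and $\deg\cF=d_0+d$ is a linear combination of those with $\deg A=d$.
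\end{lemm}
\begin{proof}
Let $Y=\Hom(V/V',V')$ with $\bs\in V'\neq V$. The contribution of $N(F)\gamma Y(F)$ to the average over $[Y]$ vanishes if $\psi$ is non-trivial on $N\cap\gamma Y\gamma^{-1}$. We may choose $\gamma$ so that $\gamma V'$ is spanned by basis vectors. It contains $\varepsilon_1$, so for some $i$ it contains $\varepsilon_i$ but not $\varepsilon_{i+1}$. Then $\gamma Y\gamma^{-1}$ contains the $i$-th simple root group, which proves cuspidality.

By unfolding, orthonormality follows if the $\psi$-coefficient of $U_n(s_A)$ along $N$ is $W_A$. The double cosets $N\backslash P/N$ are represented by monomial matrices $\gamma$ fixing $\varepsilon_1$, and $\gamma$ contributes only if $\psi(\gamma u\gamma^{-1})=\psi(u)$ on $N\cap\gamma^{-1}N\gamma$. If $\gamma$ fixes $\varepsilon_1,\dots,\varepsilon_i$, this group contains the $i$-th simple root group, which forces $\gamma\varepsilon_{i+1}=\varepsilon_{i+1}$. So only $\gamma=1$ contributes.

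The last assertion is the Fourier expansion of cusp forms \cite{Shalika}, because spherical Whittaker functions are supported where $D_1\leq\dots\leq D_n$.
\end{proof}

For a pair $(\cF,\bs)$, consider the smallest step of the Harder--Narasimhan filtration whose generic fibre contains $\bs$, and let $\beta(\cF,\bs)$ be its least slope. The line subbundle through $\bs$ maps non-trivially to a semistable bundle of that slope, so its degree is at most $\beta(\cF,\bs)$.

\begin{lemm}\label{support}
If an $\bs$-cuspidal function in rank $r$ is non-zero at $\cF$, then $\deg\cF\geq r\beta(\cF,\bs)-\kappa\binom r2$.
\end{lemm}
\begin{proof}
Let $j$ be the rank of the step in question. By \eqref{gap}, $\mu_i-\mu_{i+1}\leq\kappa$ for $i\geq j$. Hence $\mu_i\geq\mu_j-\kappa(i-1)$ for all $i$. Sum over $i$.
\end{proof}

\subsection{Harmonic weights}
The Poincar\'e series of $f\in\bH$ is the finitely supported function on bundles
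\begin{equation}\label{Poincare}
\cP(f)(\cF)=(q-1)^{-1/2}\sum_{0\neq\bs\in\Hom(\Omega^{n-1},\cF)}U_n(f)(\cF,\bs).
\end{equation}
We have $\cP(f)=f\cP(1)$, and the summand is unchanged when $\bs$ is multiplied by a scalar.

Choose a representative $\pi$ of each class in $\cA_n$ and a spherical vector $\varphi_\pi$ in it. Its Whittaker function does not vanish at $\cF_\emptyset$. By multiplicity one, the $\varphi_\pi$ therefore restrict to an orthogonal basis of the cusp forms on bundles of degree $d_0$. We scale them so that this basis is orthonormal, and put $w(\pi)=|\langle\cP(1),\varphi_\pi\rangle|^2$. Let $\nu_n$ be the measure that gives the class of $\pi$ the mass $w(\pi)$, spread uniformly over the twists $\pi_z$ with $|z|=1$. The cuspidal projection of $\cP(f)$ has square norm $\int|f|^2\d\nu_n$.

\begin{lemm}\label{weight}
We have $w(\pi)^{-1}=(q-1)\,q^{(g-1)n^2}\,t(\pi)R(\pi)$.
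\end{lemm}
\begin{proof}
By Cauchy's identity, $r_d(\pi)=\sum_{\deg A=d}|s_A(\pi)|^2$ is the coefficient of $u^d$ in $\sL(u,\pi\times\pi^\vee)$. Let $d$ be a large multiple of $n$. Then $\varphi_\pi$ has norm $1$ in degree $d_0+d$, and by Riemann--Roch every gapless $\cF$ of that degree has $\dim\Hom(\Omega^{n-1},\cF)=d-(g-1)n^2$. Since $|\langle U_n(s_A),\varphi_\pi\rangle|^2=(q-1)w(\pi)|s_A(\pi)|^2$, Lemma \ref{mirabolic} and Parseval's identity give
\[q^{d-(g-1)n^2}-1=(q-1)\,w(\pi)\,r_d(\pi).\]
By \eqref{RH}, $q^{-d}r_d(\pi)\to t(\pi)R(\pi)$ along the multiples of $n$.
\end{proof}

\begin{prop}[Large sieve]\label{sieve}
If $f\in\bH$ has degree at most $Cn$, then $\int|f|^2\d\nu_n\leq q^{(1+C)^2}\|f\|^2$.
\end{prop}
\begin{proof}
We may suppose that $f\in\bH_d$. The left side is at most the square norm of the restriction of $\cP(f)$ to gapless bundles, and $\|U_n(f)\|\leq\|f\|$. By Cauchy--Schwarz in \eqref{Poincare}, it suffices to show that $\dim\Hom(\Omega^{n-1},\cF)\leq(1+C)^2$ for $\cF$ gapless of degree $d_0+d$.

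The numbers $y_i=\mu_i-\kappa(n-i)$ are non-decreasing with sum $d$, so $y_1\leq C$. Suppose that exactly $j\geq1$ slopes are at least $\kappa(n-1)$. Then $y_i\geq\kappa\min(i-1,j-1)$, hence $d\geq(j-1)n$ and $j\leq1+C$. So all sections of $\cF\otimes\Omega^{1-n}$ lie in a subbundle of rank at most $1+C$ with slopes in $[0,C]$. Finally, a semistable bundle of rank $r$ and slope $\mu\geq0$ has $h^0\leq r(1+\mu)$.
\end{proof}

\section{Geometric side of the Kuznetsov formula}\label{Sgeom}
\subsection{Statement}
Fix $C\geq1$ and $0<\epsilon<1$, and put
\[M=\lceil3C/\epsilon\rceil,\qquad j_0=\lceil8\log_qn\rceil .\]
Let $\cC$ be a set of representatives for the inertial classes of cuspidal representations whose rank and conductor degree are at most $M$. It is finite \cite{Harder} and does not depend on $n$. A \emph{small parameter} is a formal sum $\tau=\boxplus_a(\tau_a)_{z_a}$ of total rank at most $M$, with $\tau_a\in\cC$ and $z_a\in\mathbb C^\times$. We put $\rho(\tau)=\sum_a\rho(\tau_a)$.

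\begin{defi}
An element $f\in\bH_d$ with $d\leq Cn$ is \emph{admissible} if it involves only places of degree greater than $j_0$, and if for every small parameter $\tau$
\begin{equation}\label{adm}
f_{\tau,e}=0\qquad\text{for all } e>(1-\epsilon)\,n\,\rho(\tau).
\end{equation}
\end{defi}

\begin{theorem}\label{geometric}
Let $n$ be large in terms of $X$, $C$ and $\epsilon$. If $f\in\bH_d$ is admissible, or if $d<n$, then $\|\cP(f)\|=\|f\|$.
\end{theorem}

\subsection{Reduction to a smaller rank}
In both cases $f$ is a combination of $s_A$ with fewer than $n$ rows, so $\|U_n(f)\|=\|f\|$. By \eqref{Poincare}, it suffices to show that $\Hom(\Omega^{n-1},\cF)=\Fq\bs$ on the support of $U_n(f)$. This holds if $\cF/\bs(\Omega^{n-1})$ is a bundle whose slopes are less than $\kappa(n-1)$.

If $d<n$, this quotient is filtered by the $\Omega^{n-i}(D_i)$ with $i\geq2$, and $\deg D_i\leq d/(n+1-i)<i\leq\kappa(i-1)$. This settles that case.

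Suppose that $f$ is admissible, and let $k=\lfloor(1-\epsilon/2)n\rfloor$. The $A$ occurring in $f$ have at most $d/j_0\leq k$ rows. The value $U_n(f)(\cF,\bs)$ is a sum over the flags of $V$, with bases of their graded pieces, that begin with $\bs$. Group these flags according to their first $n-k+1$ steps. A group contributes only if $\cF_i/\cF_{i-1}=\Omega^{n-i}$ for $i\leq n-k$. In that case, by \eqref{WA} and the homogeneity of $f$, it contributes a multiple of $U_k(f)(\cF/\cF_{n-k},\bs')$, where $\bs'$ is given by the step $n-k+1$. So Theorem \ref{geometric} follows from the next proposition.

\begin{prop}\label{absorb}
If $f$ is admissible and $n$ is large, then $U_k(f)$ vanishes on bundles with $\mu_1\geq\kappa(n-1)$.
\end{prop}

\subsection{Proof of Proposition \ref{absorb}}
Suppose that $U_k(f)(\cF,\bs)\neq0$ and $\mu_1\geq\kappa(n-1)$. In this proof $V=F^k$. Put $\delta=\kappa(k-1)$, so that $\mu_1\geq\delta+\epsilon n$.

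\subsubsection{A large gap}
The bundle $\cF$ is filtered by line bundles $\Omega^{k-i}(D_i)$, with $D_i\geq0$ of total degree $d$. Hence a subsheaf of rank $r$ has degree at most $r\delta+d$, and at most $2C/\epsilon\leq M$ slopes are $\geq\delta+\epsilon n/2$. So there is $m$ with $1\leq m\leq M$ such that
\[\mu_m\geq\delta+\epsilon n/2,\qquad\mu_m-\mu_{m+1}\geq\epsilon n/2M .\]
Let $\cG$ be the step of rank $m$ of the Harder--Narasimhan filtration, and let $\cQ=\cF/\cG$. By Lemma \ref{support},
\[\beta:=\beta(\cF,\bs)\leq\delta+d/k\leq\delta+M<\mu_m.\]
Therefore $\bs$ has non-zero image in $\cQ$. The line subbundle of $\cQ$ through this image is $\mathcal L=\Omega^{k-1}(c)$, where $c\geq0$ and $\deg c\leq\beta-\delta\leq M$.

Let $\mathcal H\subseteq\cQ$ be a subbundle of rank $r+1$ containing $\mathcal L$. For the filtration induced by the Harder--Narasimhan filtration of $\cQ$, it has a non-zero graded piece inside the semistable piece of slope $\beta$. So $\deg\mathcal H\leq r\mu_{m+1}+\beta$, and consequently
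\begin{equation}\label{biggap}
\mu_{\max}(\cQ/\mathcal L)\leq\mu_{m+1}+M<\mu_m-\kappa .
\end{equation}

\subsubsection{A partial constant term}
Let $V_1$ be the generic fibre of $\cG$, and choose a complement $V_2$ containing $\bs$. We regard $\cQ$ as a lattice in $V_2$. Put
\[Y=\Hom(V_2,V_1),\qquad Y_0=\Hom(V_2/F\bs,V_1)=Y\cap P .\]
For $f'\in\bH$, let $\Psi_{f'}$ be the average of $U_k(f')$ over $[Y_0]$. It equals $f'\Psi_1$, and it vanishes where $\bs$ is not regular. By \eqref{gap} and \eqref{biggap}, $\Psi_f(\cF)=U_k(f)(\cF)\neq0$.

Write $\cF=y(\cG\oplus\cQ)$ with $y\in Y(\AAA)$. Since $\bs$ is regular, $y(\bs)$ is an integral section of $\cG\otimes\Omega^{1-k}$. Modulo $Y_0(\AAA)$ and the stabilizer of $\cG\oplus\cQ$, the element $y$ is determined by the reduction $x$ of $y(\bs)$ modulo $c$. As $\Psi_f$ is $Y_0(\AAA)$-invariant, we may replace $y$ by its component at the places of $c$. For lattices $\cG_1$ in $V_1$ and $\cQ_1$ in $V_2$, put
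\[\phi_{f'}(\cG_1,\cQ_1)=\Psi_{f'}\big(y(\cG_1\oplus\cQ_1)\big).\]
Then $\phi_f(\cG,\cQ)\neq0$.

Let $v\notin c$. We claim that, on pairs with $\cQ_1\subseteq\cQ$,
\begin{equation}\label{Hecke}
\phi_{e_{v,i}f'}=\sum_{i_1+i_2=i}q_v^{\,i_1(k-m-2)/2-i_2m/2}\,(e_{v,i_1}\otimes e_{v,i_2})\,\phi_{f'} .
\end{equation}
Both sides vanish unless $\bs$ is regular in $\cQ_1$, and in that case $\bs$ does not vanish at $v$. A sublattice occurring in $e_{v,i}$ has an intersection $\cG_2\subseteq\cG_1$ with $V_1$ and a projection $\cQ_2\subseteq\cQ_1$, of colengths $i_1$ and $i_2$. Those with given $(\cG_2,\cQ_2)$ are the graphs of the linear maps $\cQ_2/\cQ_1(-v)\to\cG_1/\cG_2$. Only those containing $\bs$ contribute. If $\bs$ is regular in $\cQ_2$, there are $q_v^{i_1(k-m-i_2-1)}$ of them, and each is a translate of $y(\cG_2\oplus\cQ_2)$ under $Y_0(F_v)$. Inserting the normalizing factors of the Hecke operators gives \eqref{Hecke}.

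Since $j_0\geq M$, the element $f$ involves no place of $c$. The exponent in \eqref{Hecke} is linear in $(i_1,i_2)$, so there are constants $a_e$ such that
\begin{equation}\label{expansion}
\phi_f(\cG,\cQ)=\sum_ea_e\,\big((\Delta_ef)\phi_1\big)(\cG,\cQ).
\end{equation}
We show that every term is zero, which is the desired contradiction.

\subsubsection{Small $e$}
For fixed $\cG_1$, the function $\phi_1(\cG_1,\cdot)$ on lattices in $V_2$ is $\bs$-cuspidal. Indeed, the stabilizer of $\bs$ in $GL(V_2)$ lies in $P$, normalizes $Y_0$, and commutes with $y$ modulo $Y_0$. Moreover, if $\bs\in V'\subsetneq V_2$, the group $Y_0\cdot\Hom(V_2/V',V')$ contains $\Hom(V/(V_1\oplus V'),V_1\oplus V')$ as a normal subgroup, and $U_k(1)$ has average zero over the latter.

The term $e$ of \eqref{expansion} involves values $\phi_1(\cG_1,\cQ_1)$ with $\deg\cG_1=\deg\cG-e$ and with $\cQ_1=\cQ$ along $c$. If such a value is non-zero, then $\deg\cG_1+\deg\cQ_1=\kappa\binom k2$ and $\mathcal L\subseteq\cQ_1$. Lemma \ref{support} gives
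\[\deg\cQ_1\geq(k-m)(\delta+\deg c)-\kappa\tbinom{k-m}2,\quad\text{that is,}\quad\deg\cG_1\leq\kappa\tbinom m2-(k-m)\deg c .\]
As $\deg\cG\geq m(\delta+\epsilon n/2)$, the term $e$ vanishes unless
\begin{equation}\label{bige}
e\geq m\delta+(k-m)\deg c>(1-\epsilon)\,n\,(\kappa m+\deg c).
\end{equation}

\subsubsection{Large $e$}
Fix $\cQ_1$ equal to $\cQ$ along $c$. The function $\gamma\mapsto\Psi_1(\gamma y(\cG\oplus\cQ_1))$ on $GL(V_1)(\AAA)$ equals $\phi_1(\gamma\cG,\cQ_1)$ when $\gamma$ is trivial along $c$. It is left invariant under $GL(V_1)(F)$. It is right invariant under the elements that preserve $\cG$ and fix $x$. These contain a conjugate of the group $K_1(c)\subseteq GL_m(\cO)$ of matrices fixing a basis vector modulo $c$.

By the spectral decomposition \cite{MW2}, every representation occurring in
\[L^2\big(GL_m(F)\backslash GL_m(\AAA)/K_1(c)\big)\]
is a constituent of a representation induced from twists $(\tau_a)_{z_a}$ of cuspidal representations, and this induced representation has a $K_1(c)$-fixed vector. At each place, the existence of such a vector is unaffected by unramified twists of the inducing data. For a general twist the local induced representation is irreducible and generic, and its conductor is the sum of the conductors of the $\tau_a$. By the theory of new vectors \cite{JPSS1}, this sum is at most $c$. Thus $\tau=\boxplus_a(\tau_a)_{z_a}$ is a small parameter with $\rho(\tau)\leq\kappa m+\deg c$.

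Let $e$ satisfy \eqref{bige}, and write $\Delta_ef=\sum_lf'_l\otimes f''_l$ with the $f_l''$ linearly independent. By \eqref{adm}, $f'_l(\tau)=0$ for all these $\tau$. So $f_l'$ acts by zero on the above $L^2$-space. As it acts by finite sums, it kills every function on the double quotient. Hence the term $e$ of \eqref{expansion} vanishes. This proves Proposition \ref{absorb} and Theorem \ref{geometric}. \qed

\section{Counting vector bundles}
\subsection{Absolutely indecomposable bundles}
Let $\alpha_i$ and $q/\alpha_i$, for $1\leq i\leq g$, be the Weil numbers of $X$. Write $a$ and $l$ for the arm and the leg of a box of a partition, and put
\[\Xi=\sum_\lambda T^{|\lambda|}\,\Xi_\lambda,\qquad\Xi_\lambda=\prod_{\square\in\lambda}\frac{\prod_{i=1}^g(q^a-\alpha_i^{-1}z^{l+1})(q^{a+1}-\alpha_iz^l)}{(q^a-z^{l+1})(q^{a+1}-z^l)}.\]
With $\mu$ the M\"obius function, let $\mathrm{Log}\,\Xi=\sum_{j\geq1}\frac{\mu(j)}j\log\Xi(q^j,z^j,\alpha_i^j,T^j)$. The theorem of Schiffmann and Mellit \cite[Theorem 1.1]{Mellit}, with the partitions transposed, states the following. The coefficient $I_n(z)$ of $T^n$ in $(q-1)(1-z)\,\mathrm{Log}\,\Xi$ is a Laurent polynomial, and $I_n(1)$ is the number of absolutely indecomposable bundles of rank $n$ and any given degree.

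\begin{lemm}\label{Kac}
With an implied constant depending only on $g$,
\[I_n(1)=hq^{(g-1)(n^2-1)}\zeta_X(2)\cdots\zeta_X(n)+O\big(n^6q^{(g-1)n(n-1)+1}\big).\]
\end{lemm}
\begin{proof}
The function $(q-1)(1-z)\Xi_{(n)}$ is holomorphic on the annulus $|\log|z||\leq1/(20n^2)$, and its value at $z=1$ is the main term. By the maximum principle, it suffices to bound the rest of $I_n(z)$ on the boundary of the annulus.

There a box with $a\geq1$ contributes at most $q^{(g-1)(2a+1)}(1+Bq^{-a})$, and a box with $a=0$ at most $Bn^2q^{g-1}$, where $B$ depends only on $g$. So a row of length $r$ contributes at most $Bn^2q^{(g-1)r^2}$. The coefficient of $T^n$ in $\log\Xi$ is a sum of products of $\Xi_\lambda$, with coefficients at most $1$ in absolute value. At most $(2n)^r$ of these products have $r$ rows in all, and their lengths satisfy $\sum n_i^2\leq n(n-r+1)$. So the products with $r\geq2$ contribute at most
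\begin{equation}\label{rows}
\sum_{r=2}^n(Bn^3)^rq^{(g-1)n(n-r+1)}=O\big(n^6q^{(g-1)n(n-1)}\big).
\end{equation}
The same argument bounds the term $j\geq2$ of $\mathrm{Log}$ by $O(n^3q^{(g-1)n^2/j})$. Finally $(q-1)(1-z)=O(q)$.
\end{proof}

\subsection{An upper bound for the family}
\begin{prop}\label{upper}
We have $|\cA_n|\leq(c_X+o(1))\,q^{(g-1)n^2}$.
\end{prop}
\begin{proof}
The number $|\cA_n|$ is the dimension of the space of cusp forms in degree $d_0$. So it is at most the number of gapless bundles of that degree.

An indecomposable bundle of rank $m$ that is not absolutely indecomposable is the direct image of an absolutely indecomposable bundle of rank $m/t$ on $X\otimes\mathbb F_{q^t}$, for some $t\geq2$. By Lemma \ref{Kac}, which is uniform in $q$, there are $O(mq^{(g-1)m^2/2+m})$ of these in each degree. So the number of indecomposable bundles of rank $m$ is $(c_X+o(1))q^{(g-1)m^2}$, uniformly in the degree.

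A gapless bundle of degree $d_0$ has its slopes in $[0,\kappa(n-1)]$, so each direct summand has one of $O(n^2)$ possible degrees. The number of decomposable gapless bundles is therefore bounded by \eqref{rows}.
\end{proof}

\section{Spectral side of the Kuznetsov formula}
\subsection{The spectral expansion}
\begin{prop}\label{spectral}
For $f\in\bH_d$, the number $\|\cP(f)\|^2$ equals
\[\sum_{r\geq1}\frac{(q-1)^{r-1}}{r!}\sum_{n_1+\dots+n_r=n}q^{-\kappa\sum_{a<a'}n_an_{a'}}\int\frac{|f(\pi_1\boxplus\dots\boxplus\pi_r)|^2}{\prod_{a<a'}|L(1,\pi_a\times\pi_{a'}^\vee)|^2}\,\prod_a\d\nu_{n_a}(\pi_a).\]
\end{prop}
\begin{proof}
This is the usual expansion, and we only follow the constants. We apply Parseval's identity for the spectral decomposition (\cite[Ch.~VI]{MW2}, \cite[Ch.~VI]{Laf1}) to
\[\cP'=(q-1)^{1/2}\cP(f)=\sum_{\gamma\in N(F)\backslash GL_n(F)}(fW_\emptyset)(\gamma\,\cdot\,).\]
Let $Q$ be the standard parabolic subgroup of type $(n_1,\dots,n_r)$, with Levi subgroup $M_Q$ and unipotent radical $N_Q$. It contributes $\frac1{r!}\int|\langle\cP',E(\varphi)\rangle|^2$, where $E(\varphi)$ is the Eisenstein series and the integral is over the spherical discrete spectrum of $M_Q$ with its Plancherel measure. Here $\vol\,M_Q(\cO)=(\vol\,N_Q(\cO))^{-1}$ and $\vol\,N_Q(\cO)=q^{(1-g)\dim N_Q}$.

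Let $t_n$ be a diagonal id\`ele defining $\cF_\emptyset$, and let $v_n$ be the volume of $N(\AAA)\backslash N(\AAA)t_nGL_n(\cO)$. Unfolding gives $|\langle\cP',E(\varphi)\rangle|^2=v_n|W_E(t_n)|^2|f|^2$, where $W_E$ is the Whittaker coefficient of $E(\varphi)$ and $f$ is evaluated at its Satake parameters. Residual representations are not generic \cite{MW1}, so $W_E=0$ unless $\varphi=\otimes_a\varphi_a$ is cuspidal. In that case Shahidi's formula \cite[Ch.~7]{Shahidi} reads
\[|W_E(t_n)|^2=\delta_{Q'}(t_n)\,\big(\vol\,N_Q(\cO)\big)^2\,\frac{\prod_a|W_{\varphi_a}(t_{n_a})|^2}{\prod_{a<a'}|L(1,\pi_a\times\pi_{a'}^\vee)|^2},\]
where $Q'$ has the blocks of $Q$ in reverse order and $\delta_{Q'}$ is its modulus character. The product $v_n\delta_{Q'}(t_n)$ is the analogue of $v_n$ for $M_Q$. So $v_n\delta_{Q'}(t_n)\prod_a|W_{\varphi_a}(t_{n_a})|^2$ times the Plancherel measure is the cuspidal spectral measure of the corresponding Poincar\'e series on $M_Q$, namely $\prod_a(q-1)\nu_{n_a}$.
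\end{proof}

\subsection{Continuous terms}
\begin{prop}\label{continuous}
Let $f\in\bH_d$, with $d\leq Cn$, satisfy \eqref{adm} for every everywhere unramified small parameter. For $n$ large, the terms with $r\geq2$ in Proposition \ref{spectral} add up to at most $q^{-\epsilon n}\|f\|^2$.
\end{prop}
\begin{proof}
Let $m=n-\max_an_a\geq1$. Then $r\leq m+1$ and $\kappa\sum_{a<a'}n_an_{a'}\geq nm$.

\emph{Terms with $m>M$.} Let $\pi=\boxplus_a\pi_a$, $x=1-n^{-2}$ and $u=x/q$. By Cauchy--Schwarz and positivity,
\[|f(\pi)|^2\leq\|f\|^2r_d(\pi)\leq Bq^d\|f\|^2\,\sL(u,\pi\times\pi^\vee).\]
Use \eqref{RH} to write $\sL(u,\pi\times\pi^\vee)=\prod_{a,a'}\sL(u,\pi_a\times\pi_{a'}^\vee)$ in terms of $O(n^2)$ linear factors, and compare $u$ with $1/q$. The factors of the numerators, and the factors $1-zu$, change by $1+O(n^{-2})$. For the remaining factors we have $|1-zx|\geq x|1-z|$. For the $r$ of them with $a=a'$ and $z=1$, we use instead that they equal $n^{-2}$. Hence
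\[\sL(u,\pi\times\pi^\vee)\leq Bn^{2r}\prod_aR(\pi_a)\prod_{a<a'}|L(1,\pi_a\times\pi_{a'}^\vee)|^2 .\]
By Lemma \ref{weight} and Proposition \ref{upper}, $\int R\,\d\nu_{n_a}\leq B$. Since $M\geq3C$, these terms add up to at most
\[\|f\|^2\sum_{m>M}(Bn^3)^{m+1}q^{Cn-nm}\leq q^{-2n}\|f\|^2 .\]

\emph{Terms with $m\leq M$.} There are boundedly many compositions, and we may suppose that $n_1=n-m$. Fix $\tau=\pi_2\boxplus\dots\boxplus\pi_r$. By \eqref{RH}, the $L$-values not involving $\pi_1$ are bounded below. It is enough to prove, uniformly in $\tau$, that
\begin{equation}\label{smallm}
\int\frac{|f(\pi_1\boxplus\tau)|^2}{|L(1,\pi_1\times\tau^\vee)|^2}\,\d\nu_{n-m}(\pi_1)\leq q^{(1-\epsilon)\kappa mn+o(n)}\|f\|^2,
\end{equation}
for these terms then add up to at most $q^{-2\epsilon n+o(n)}\|f\|^2$.

By Cauchy's identity, $\sL(u,\pi_1\times\tau^\vee)$ is the value at $\pi_1$ of
\[\sum_A\overline{s_A(\tau)}\,s_Au^{\deg A}=\exp\sum_j\frac{\eta_ju^j}j,\qquad\eta_j=\sum_{k\deg v=j}\deg v\cdot\overline{p_{v,k}(\tau)}\,p_{v,k}.\]
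We have $\|\eta_j\|^2\leq m^2j\,|X(\mathbb F_{q^j})|$. By (F1), multiplication by $\eta_j$ has norm at most $Bq^{j/2}\sqrt n$ in degrees $O(n)$. Comparing with the series $(1-q^{1/2}u)^{-B\sqrt n}$, we see that in those degrees multiplication by the coefficient of $u^e$ in $\exp(\pm\sum_j\eta_ju^j/j)$ has norm at most $q^{e/2+o(n)}$.

With the sign $+$, this and \eqref{coprod} give $\|f_{\tau,e}\|\leq q^{e/2+o(n)}\|f\|$. By hypothesis only $e\leq(1-\epsilon)\kappa mn$ occur.

By \eqref{RH}, $|\sL(u,\pi_1\times\tau^\vee)|^{-1}\leq B^n$ on $|u|=q^{-3/4}$. So $L(1,\pi_1\times\tau^\vee)^{-1}$ differs by at most $1$ from its Taylor series at $u=1/q$ truncated in degree $B'n$, for a suitable constant $B'$. By the estimate with the sign $-$, multiplication by this truncation has norm $q^{o(n)}$. Now \eqref{smallm} follows from Proposition \ref{sieve} in rank $n-m$.
\end{proof}

Homogeneous elements of different degrees are orthogonal both in $\bH$ and in $L^2(\nu_n)$. If $d\leq n/2$, then \eqref{adm} holds trivially with $\epsilon=1/2$. Theorem \ref{geometric} and Proposition \ref{continuous} therefore give the following.

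\begin{coro}\label{orth}
Let $n$ be large. Suppose that $f$ and $f'$ are sums of admissible elements, or that they have degree at most $n/2$ and $\epsilon=1/2$. Then
\[\Big|\int f\overline{f'}\,\d\nu_n-\langle f,f'\rangle\Big|\leq q^{-\epsilon n}\|f\|\|f'\| .\]
In particular, the total mass of $\nu_n$ tends to $1$.
\end{coro}

\section{Comparison with unitary groups}
Let $\bS=\Lambda^{\otimes b}$, and let $x_{i,j}$ be the $j$-th power sum of the $i$-th factor. In this section, elements of $\bS$ have degree at most $Cn$, and $o(1)$ refers to $n\to\infty$ with $C$ and $\epsilon$ fixed. Let $\bS^\circ$ be the subalgebra generated by the $x_{i,j}$ with $j>j_0$. The orthogonal projection $\Pi^\circ$ onto it sets the other variables to zero.

For $\beta>0$, let $\Pi_\beta$ be the orthogonal projection onto the span of the $s_{\lambda^1}\otimes\dots\otimes s_{\lambda^b}$ in which each $\lambda^i$ has at most $\beta n\rho_i$ rows. Its kernel consists of the elements that vanish whenever, for each $i$, the $i$-th set of variables has $\lfloor\beta n\rho_i\rfloor$ members. By Schur orthogonality,
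\begin{equation}\label{Schur}
\langle\Pi_\beta H,\Pi_\beta H'\rangle=\int_{\prod_iU(\lfloor\beta n\rho_i\rfloor)}H\overline{H'}.
\end{equation}

Let $\iota:\bS\to\bH$ be the homomorphism with
\[\iota(x_{i,j})=-q^{-j/2}\sum_{k\deg v=j}\deg v\cdot p_{v,k}(\sigma_i)\,p_{v,k}.\]
The Euler product gives $\iota(x_{i,j})(\pi)=\Tr\,\Theta_{\pi,i}^j$. Thus $\iota(H)(\pi)=H(\Theta_{\pi,1},\dots,\Theta_{\pi,b})$ for cuspidal $\pi$ of rank $n$, and this value depends only on $\Pi_1H$.

By \eqref{RH} and the hypotheses on the $\sigma_i$,
\begin{equation}\label{Gram}
\langle\iota x_{i,j},\iota x_{i',j}\rangle=j\big(\delta_{ii'}+O(q^{-j/2})\big).
\end{equation}
Let $\|\cdot\|_*$ be the Fock norm on $\bS$ for which the $x_{i,j}$ are orthogonal with $\|x_{i,j}\|_*^2=j(1+Bq^{-j/2})$. If $B$ is large, (F2) gives
\begin{equation}\label{star}
\max(\|H\|,\|\iota H\|)\leq\|H\|_*\ \text{ on }\bS,\qquad\|H\|_*\leq(1+o(1))\|H\|\ \text{ on }\bS^\circ .
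\end{equation}

\subsection{Construction of admissible elements}
\begin{lemm}\label{iotaprime}
For $n$ large there is a graded homomorphism $\iota':\bS^\circ\to\bH$ with the following properties.
\begin{enumerate}
\item $\|\iota'H-\iota H\|=o(\|H\|)$ and $\|\iota'H\|=(1+o(1))\|H\|$.
\item If $H\in\bS^\circ$ and $\Pi_{1-\epsilon}H=H$, then $\iota'H$ is a sum of admissible elements.
\end{enumerate}
\end{lemm}
\begin{proof}
Enlarge $\cC$, and choose its representatives, so that it contains the $\sigma_i^\vee$. Fix $j>j_0$. For $\tau\in\cC$ put
\[\eta_\tau=-j^{1/2}q^{-j/2}\sum_{\deg v=j}\overline{p_{v,1}(\tau)}\,p_{v,1}.\]
If $\eta$ is a linear combination of the $p_{v,1}$ with $\deg v=j$, then $\eta(\tau)=-j^{-1/2}q^{j/2}\langle\eta,\eta_\tau\rangle$. We have $\eta_\tau=0$ unless $t(\tau)\mid j$. By \eqref{RH}, the remaining $\eta_\tau$ satisfy $\langle\eta_\tau,\eta_{\tau'}\rangle=t(\tau)\delta_{\tau\tau'}+O(q^{-j/2})$, so they are linearly independent. Let $(\eta^*_\tau)$ be the dual basis of their span, and put $\iota'(x_{i,j})=j^{1/2}\eta^*_{\sigma_i^\vee}$. Then for $\tau\in\cC$ and $z\in\mathbb C^\times$,
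\begin{equation}\label{exact}
\iota'(x_{i,j})(\tau_z)=\begin{cases}-(q^{1/2}z)^j,&\tau=\sigma_i^\vee;\\0,&\text{otherwise.}\end{cases}
\end{equation}

The element $j^{1/2}\eta_{\sigma_i^\vee}$ is the part $k=1$ of $\iota(x_{i,j})$, and the rest has square norm $O(jq^{-j/2})$. So on the linear elements of $\bS^\circ$ we have $\|\iota-\iota'\|=O(q^{-j_0/4})=O(n^{-2})$. By \eqref{Gram}, $\iota$ is within $O(n^{-4})$ of an isometry there. Now (1) follows from (F2).

For (2) we may take $H$ homogeneous. Let $\tau$ be a small parameter, and let $Z_i$ be the multiset of the $z_a$ with $\tau_a=\sigma_i^\vee$. By \eqref{exact}, $\sum_e(\iota'H)_{\tau,e}u^e$ is obtained by making in $H$ the substitution
\[x_{i,j}\mapsto x_{i,j}-\sum_{z\in Z_i}(q^{1/2}zu)^j\]
and applying $\iota'$. Since $H\in\bS^\circ$, we may make this substitution for all $j\geq1$. It then sends $s_\lambda$ in the $i$-th factor to $\sum_{\mu\subseteq\lambda}(-q^{1/2}u)^{|\mu|}s_{\mu'}(Z_i)\,s_{\lambda/\mu}$, where $\mu'$ is the conjugate partition. A contributing $\mu$ has at most $|Z_i|$ columns and at most $(1-\epsilon)n\rho_i$ rows. So the degree in $u$ is at most $(1-\epsilon)n\sum_i|Z_i|\rho_i\leq(1-\epsilon)n\rho(\tau)$.
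\end{proof}

The projections $\Pi^\circ$ and $\Pi_\beta$ do not commute. The next lemma replaces $\Pi^\circ$ by a nearby operator that is compatible with the $\Pi_\beta$.

\begin{lemm}\label{theta}
For $n$ large there is a graded endomorphism $\theta$ of $\bS$ such that
\[\theta=\theta\Pi^\circ,\qquad\Pi_\beta\theta=\Pi_\beta\theta\Pi_{\beta+\epsilon}\ \ (\beta>0),\qquad\|\theta H-\Pi^\circ H\|_*=o(\|H\|).\]
\end{lemm}
\begin{proof}
Let $n_0=\lfloor\epsilon n\rfloor$ and $Q_i(u)=\sum_{j\leq j_0}x_{i,j}u^j/j$. Let $P_i(u)$ be the Taylor polynomial of degree $n_0$ of $e^{Q_i(u)}$, and write $-\log P_i(u)=\sum_jr_{i,j}u^j/j$. The $r_{i,j}$ are polynomials in $x_{i,1},\dots,x_{i,j_0}$. We have $r_{i,j}=-x_{i,j}$ for $j\leq j_0$, and $r_{i,j}=0$ for $j_0<j\leq n_0$. Let $\theta$ be the algebra homomorphism $x_{i,j}\mapsto x_{i,j}+r_{i,j}$. The first identity is clear.

The value of $\theta H$ on $b$ sets of variables is the value of $H$ on the sets obtained by adjoining the $n_0$ inverse roots of $P_i$ to the $i$-th one. Hence $\theta$ maps $\ker\Pi_{\beta+\epsilon}$ into $\ker\Pi_\beta$, which is the second identity.

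For the estimate, we measure an element by its norm as a multiplication operator on $(\bS,\|\cdot\|_*)$ truncated in degree $Cn$. By (F1), $x_{i,j}$ has norm $O(\sqrt n)$. So $Q_i(u)$ has norm $O(n^{9/10})$ for $|u|\leq q^{1/20}$. By Cauchy's inequalities, $e^{-Q_i}P_i-1$ has norm at most $q^{-\epsilon n/30}$ for $|u|\leq1$. Taking the logarithm, $r_{i,j}$ has norm at most $2jq^{-\epsilon n/30}$ for $j>n_0$. By Taylor's formula,
\[\theta=\exp\Big(\sum_i\sum_{j>n_0}r_{i,j}\frac{\partial}{\partial x_{i,j}}\Big)\circ\Pi^\circ .\]
Each derivative has norm $O(\sqrt n)$, so the exponent has norm $o(1)$. We conclude by \eqref{star}.
\end{proof}

\begin{prop}\label{compare}
Let $H,H'\in\bS^\circ$ depend on $n$ and have bounded norm. Suppose that
\[\lim_{\epsilon\to0}\limsup_{n\to\infty}\|(\Pi_{1+\epsilon}-\Pi_{1-3\epsilon})H\|=0,\]
and likewise for $H'$. Then $\int\iota H\,\overline{\iota H'}\,\d\nu_n=\langle\Pi_1H,\Pi_1H'\rangle+o(1)$.
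\end{prop}
\begin{proof}
Fix $\epsilon<1/3$, and let $\delta=\|(\Pi_{1+\epsilon}-\Pi_{1-3\epsilon})H\|$. Put $H_1=\Pi_{1-2\epsilon}H$ and $H_2=\theta^*H_1$, where the adjoint is taken for the Hall inner product. The adjoint of Lemma \ref{theta} shows that
\[H_2\in\bS^\circ,\qquad\Pi_{1-\epsilon}H_2=H_2,\qquad H_2=\Pi^\circ H_1+o(1).\]
As $H=\Pi^\circ H=\theta H+o(1)$, the same lemma gives
\[\Pi_{1-3\epsilon}H=\Pi_{1-3\epsilon}\theta H_1+o(1)=\Pi_{1-3\epsilon}\Pi^\circ H_1+o(1).\]
Therefore $\|H_1-\Pi^\circ H_1\|^2\leq\|H_1\|^2-\|\Pi_{1-3\epsilon}H\|^2+o(1)\leq\delta^2+o(1)$. It follows that
\begin{equation}\label{close}
\|\Pi_\beta H-H_2\|\leq2\delta+o(1)\qquad\text{for }\beta\in\{1,1+\epsilon\}.
\end{equation}

Let $K=H-H_2\in\bS^\circ$. By Lemma \ref{theta} and \eqref{star}, $\|\iota K-\iota\theta K\|=o(1)$. The elements $\iota\theta K$ and $\iota\theta\Pi_{1+\epsilon}K$ take the same values on cuspidal representations of rank $n$, because $\Pi_1\theta=\Pi_1\theta\Pi_{1+\epsilon}$. The second has norm at most $2\delta+o(1)$, by \eqref{close}, Lemma \ref{theta} and \eqref{star}. So Proposition \ref{sieve} and Lemma \ref{iotaprime}(1) give
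\[\|\iota H-\iota'H_2\|_{L^2(\nu_n)}\leq2q^{(1+C)^2/2}\,\delta+o(1).\]
The constant in front of $\delta$ does not depend on $\epsilon$.

Construct $H_2'$ from $H'$ in the same way. By Lemma \ref{iotaprime} and Corollary \ref{orth},
\[\int\iota'H_2\,\overline{\iota'H_2'}\,\d\nu_n=\langle H_2,H_2'\rangle+o(1).\]
Now use \eqref{close} with $\beta=1$, let $n\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\subsection{The limit law with harmonic weights}
\begin{prop}\label{harmonic}
Under $\nu_n$, the tuple $\xi_\pi$ converges in law to $\xi_\infty$.
\end{prop}
\begin{proof}
For a tuple of functions $\phi=(\phi_i)$, write $\xi(\phi)=\sum_i\int\phi_i\,\d\xi_i$. Suppose first that the $\phi_i$ are real and that $\widehat\phi_i\in C_c^\infty(\mathbb R\setminus\{0\})$. By Poisson summation,
\begin{equation}\label{Poisson}
\xi_\pi(\phi)=2\,\mathrm{Re}\,\iota(Z)(\pi),\qquad Z=\frac1n\sum_i\sum_{j>0}\widehat\phi_i(j/n)\,x_{i,j}.
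\end{equation}
For fixed $r$ and large $n$, the power $Z^r$ lies in $\bS^\circ$, has degree $O(n)$, and has square norm $r!\|Z\|^{2r}=O(1)$.

On $\prod_iU(\lfloor\beta n\rho_i\rfloor)$, the function $Z$ is the linear statistic of the rescaled eigenangles attached to the Schwartz functions $\phi_i^+$ with Fourier transforms $\widehat\phi_i1_{>0}$. The correlation functions of the rescaled eigenangles are bounded over a period, and they converge to those of independent sine processes $\xi^\beta$ of densities $\beta\rho_i$. By dominated convergence, all mixed moments of $Z$ and $\overline Z$ converge to those of $\xi^\beta(\phi^+)$, and the limits are continuous in $\beta$. By \eqref{Schur}, the powers of $Z$ therefore satisfy the hypothesis of Proposition \ref{compare}. So all moments of $\xi_\pi(\phi)$ under $\nu_n$ converge to those of $\xi_\infty(\phi)$. The latter has exponential moments, since the $k$-point function of a sine process of density $\rho$ is at most $\rho^k$. Hence $\xi_\pi(\phi)\to\xi_\infty(\phi)$ in law.

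Because $\nu_n$ is invariant under twisting, $\xi_{\pi,i}$ has intensity at most $\rho_i\,\d x$. So the laws of $\xi_\pi$ are tight, and any limit point $\xi$ obeys the same bound. This bound lets us pass to the limit for continuous integrable test functions, and it shows that the law of $\xi(\phi)$ depends continuously on $\phi\in(L^1)^b$. The functions $\phi_i$ considered above are dense among the real integrable functions of integral zero. Hence $\xi(\phi)$ and $\xi_\infty(\phi)$ have the same law whenever all $\int\phi_i$ vanish.

For arbitrary $\phi_i\in C_c(\mathbb R)$, subtract $\delta^{-1}(\int\phi_i)1_{[0,\delta]}$ from $\phi_i$. This changes $\xi(\phi)$ and $\xi_\infty(\phi)$ only on events of probability $O(\delta)$. So they have the same law for all $\phi$, and $\xi$ has the law of $\xi_\infty$.
\end{proof}

\section{Proof of the main theorems}
\subsection{Removing the weights}
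For $\cB\subseteq\cA_n$, write $w(\cB)=\sum_{\pi\in\cB}w(\pi)$.

\begin{prop}\label{remove}
Theorem \ref{count} holds. Moreover, let $\cB_n\subseteq\cA_n$. If $w(\cB_n)\to0$, then $|\cB_n|/|\cA_n|\to0$. If $\liminf w(\cB_n)>0$, then $\liminf|\cB_n|/|\cA_n|>0$.
\end{prop}
\begin{proof}
Put
\[\Gamma_j=q^{-j}\sum_{k\deg v=j}\deg v\,|p_{v,k}|^2,\qquad S_I=\sum_{j\leq I}\frac{\Gamma_j-1}j,\qquad J=\lceil5\log_qn\rceil .\]
Let $t=t(\pi)$. By \eqref{RH}, $\Gamma_j(\pi)=t1_{t\mid j}+O(n^2q^{-j/2})$ and $\log R(\pi)=\sum_j(\Gamma_j(\pi)-1)/j$. The series $\sum_j(t1_{t\mid j}-1)/j$ has sum $-\log t$ and non-positive partial sums. Hence $\log(tR(\pi))\geq S_J(\pi)-o(1)$, uniformly in $\pi$. By Lemma \ref{weight}, every $\cB\subseteq\cA_n$ satisfies
\begin{equation}\label{lower}
|\cB|\geq(1-o(1))(q-1)\,q^{(g-1)n^2}\sum_{\pi\in\cB}w(\pi)e^{S_J(\pi)} .
\end{equation}

In the Gaussian model of $\bH$, the $\Gamma_j$ are independent and $\EE(\Gamma_j-1)^2=O(j^2q^{-j})$. So $S_I$ converges in $L^2$ to a variable $S_\infty$. By Corollary \ref{orth}, the same second moment bound holds under $\nu_n$ for $j\leq J+1$. That corollary also shows that any finite set of the $p_{v,k}(\pi)$ converges in moments, hence in law, to the Gaussian model. Therefore $S_J$ converges in law under $\nu_n$ to $S_\infty$. By independence, Jensen's inequality and Mertens' theorem for $X$,
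\[\EE\,e^{S_\infty}\geq\lim_{I\to\infty}\EE\,e^{S_I}=\lim_{I\to\infty}e^{-\sum_{j\leq I}1/j}\prod_{k\deg v\leq I}(1-q_v^{-k})^{-1}=\frac{c_X}{q-1}.\]

If $w(\cB_n)\to0$, then \eqref{lower} and Fatou's lemma give $|\cA_n\setminus\cB_n|\geq(c_X-o(1))q^{(g-1)n^2}$. This matches Proposition \ref{upper}. So $|\cA_n|\sim c_Xq^{(g-1)n^2}$ and $|\cB_n|=o(|\cA_n|)$. The last assertion of the proposition follows from \eqref{lower} and the tightness of $S_J$.

Finally, if $t(\pi)>1$, then $\Gamma_J(\pi)=0$ or $\Gamma_{J+1}(\pi)=0$. By the second moment bound, these $\pi$ have total weight $o(1)$. So they form a proportion $o(1)$ of $\cA_n$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{corr}}
For an integer $T\geq1$, put
\[\Phi_T(\xi)=\frac1T\sum_{a=0}^{T-1}\Phi(\xi+a),\qquad Y_\pi(x)=\frac1n\sum_{a=0}^{n-1}\Phi(\xi_\pi+x+a).\]
Since $\xi_\pi$ has period $n$, the function $Y_\pi$ has period $1$ and is unchanged when $\Phi$ is replaced by $\Phi_T$. By Proposition \ref{harmonic},
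\[\limsup_{n\to\infty}\sum_{\pi\in\cA_n}w(\pi)\int_0^1|Y_\pi(x)-\EE\Phi(\xi_\infty)|\,\d x\leq\EE\,|\Phi_T(\xi_\infty)-\EE\Phi(\xi_\infty)| .\]
The sine process is mixing \cite{Soshnikov}, hence so is $\xi_\infty$, and the right side tends to $0$ as $T\to\infty$. So the left side is zero. By Proposition \ref{remove},
\begin{equation}\label{conc}
\int_0^1|Y_\pi(x)-\EE\Phi(\xi_\infty)|\,\d x\longrightarrow0
\end{equation}
in probability, for $\pi$ uniform in $\cA_n$. As $\Phi$ is bounded, this proves Theorem \ref{main}.

For Corollary \ref{corr}(1), the relevant function $\Phi$ is continuous and is bounded by a power of the number of points in a fixed interval. Majorize the indicator function of the interval by a Schwartz function with compactly supported Fourier transform. As in \eqref{Poisson}, the number of points is then at most $B+2|\eta(\pi)|$, where $\eta\in\bH$ is linear, of degree $O(n)$ and of bounded norm. By Proposition \ref{sieve}, each of its moments under $\nu_n$ is bounded. So $\Phi$ is approximated by its truncations in $L^1(\nu_n)$, uniformly in $n$, and the proof of \eqref{conc} applies to it.

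For (2), apply Theorem \ref{main} to the indicator function of the event $\xi_i((0,y/\rho_i])=0$. If $\varsigma_\pi$ is the distribution of the normalized spacings, the average over translates equals $\int\max(x-y,0)\,\d\varsigma_\pi(x)$. For each $y>0$ this converges in probability to the gap probability of the sine process of density $1$. These functions of $y$ are convex, so their derivatives converge too. Thus $\varsigma_\pi((y,\infty))$ converges in probability to the tail of the GUE spacing distribution. Since this distribution is continuous, the convergence is uniform in $y$. \qed

\subsection{Proof of Theorem \ref{low}}
Let $\cB_n\subseteq\cA_n$ consist of the classes whose central character $\omega_\pi$ is trivial on $\Pic^0_X(\Fq)$. The function $\cP(1)$ is supported on bundles whose maximal destabilizing subbundle is $\Omega^{n-1}$. So it is orthogonal to its translate by any non-trivial $D\in\Pic^0_X(\Fq)$. It has norm $1$, and it differs from its cuspidal projection by $o(1)$. Hence $\sum_\pi w(\pi)\omega_\pi(D)=o(1)$ for such $D$, and $w(\cB_n)\to1/h$. By Proposition \ref{remove}, $\cB_n$ is a positive proportion of $\cA_n$. Therefore \eqref{conc} holds for $\pi$ uniform in $\cB_n$, and almost all classes in $\cB_n$ have $t(\pi)=1$.

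Take $\Phi(\xi)=e^{-\xi(\phi)}$, where the $\phi_i\geq0$ are Lipschitz functions of compact support. Each $\xi_{\pi,i}$ has exactly $n\rho_i$ points in a period, so the functions $Y_\pi$ are Lipschitz, uniformly in $\pi$ and $n$. Hence \eqref{conc} implies that $\sup_x|Y_\pi(x)-\EE\Phi(\xi_\infty)|\to0$ in probability.

Every member of $\cA_n^0$ lies in a class of $\cB_n$, and such a class contains $n/t(\pi)$ members of $\cA_n^0$. If $\pi$ is one of them and $t(\pi)=1$, they are the $\pi_z$ with $z^n=1$, and the average of $\Phi(\xi_{\pi_z})$ over them is $Y_\pi(0)$. So the average of $\Phi(\xi_\pi)$ over $\cA_n^0$ tends to $\EE\Phi(\xi_\infty)$. Convergence of these Laplace functionals is convergence in law.

The set of $\xi$ such that some $\xi_i$ charges $0$ is closed, and it has probability zero for $\xi_\infty$. This gives the assertion on central values. \qed

\begin{thebibliography}{MPPRW}
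\bibitem[AIM]{AIM} American Institute of Mathematics, \emph{$L$-functions and random matrix theory}, problem list, entry ``Fixed $q$'', \url{https://aimath.org/WWN/lrmt/articles/html/148a}.
\bibitem[AMPT]{AMPT} J. Andrade, S. J. Miller, K. Pratt, M.-T. Trinh, \emph{Zeros of Dirichlet $L$-functions over function fields}, arXiv:1404.2435.
\bibitem[BDPW]{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen, C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.
\bibitem[BL]{BL} E. Bogomolny, P. Leboeuf, \emph{Statistical properties of the zeros of zeta functions: beyond the Riemann case}, Nonlinearity 7 (1994).
\bibitem[CS]{CS} W. Casselman, J. Shalika, \emph{The unramified principal series of $p$-adic groups II}, Compositio Math. 41 (1980).
\bibitem[CIS]{CIS} J. B. Conrey, H. Iwaniec, K. Soundararajan, \emph{Asymptotic large sieve}, arXiv:1105.1176.
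\bibitem[De1]{Weil2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[De2]{Deligne} P. Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque 369 (2015).
\bibitem[DS]{DS} P. Diaconis, M. Shahshahani, \emph{On the eigenvalues of random matrices}, J. Appl. Probab. 31A (1994).
\bibitem[Dr]{Drinfeld} V. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).
\bibitem[ERR]{ERR} A. Entin, E. Roditty-Gershon, Z. Rudnick, \emph{Low-lying zeros of quadratic Dirichlet $L$-functions, hyper-elliptic curves and random matrix theory}, Geom. Funct. Anal. 23 (2013).
\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).
\bibitem[Ha]{Harder} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).
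\bibitem[JPS1]{JPSS1} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981); correction by H. Jacquet, Pacific J. Math. 260 (2012).
\bibitem[JPS2]{JPSS2} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem[KS1]{KS1} N. Katz, P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS Colloq. Publ. 45, 1999.
\bibitem[KS2]{KS2} N. Katz, P. Sarnak, \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. 36 (1999).
\bibitem[KM]{KM} E. Kowalski, P. Michel, \emph{The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions}, Duke Math. J. 100 (1999).
\bibitem[KPS]{KPS} P. Koymans, C. Pagano, M. Shusterman, \emph{Chowla's non-vanishing conjecture over $\Fq(T)$}, arXiv:2609.11855.
\bibitem[La1]{Laf1} L. Lafforgue, \emph{Chtoucas de Drinfeld et conjecture de Ramanujan--Petersson}, Ast\'erisque 243 (1997).
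\bibitem[La2]{Laf2} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[LY]{LY} J. Liu, Y. Ye, \emph{Superposition of zeros of distinct $L$-functions}, Forum Math. 14 (2002).
\bibitem[Ma]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.
\bibitem[Me]{Mellit} A. Mellit, \emph{Poincar\'e polynomials of moduli spaces of Higgs bundles and character varieties (no punctures)}, Invent. Math. 221 (2020); arXiv:1707.04214.
\bibitem[MPPRW]{MPPRW} J. Miller, P. Patzt, D. Petersen, O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.
\bibitem[MW1]{MW1} C. M{\oe}glin, J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $GL(n)$}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989).
\bibitem[MW2]{MW2} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge, 1995.
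\bibitem[Mo]{Montgomery} H. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. 24 (1973).
\bibitem[RS]{RS} Z. Rudnick, P. Sarnak, \emph{Zeros of principal $L$-functions and random matrix theory}, Duke Math. J. 81 (1996).
\bibitem[Sa1]{Sawin1} W. Sawin, \emph{The equidistribution of $L$-functions of twists by Witt vector Dirichlet characters over function fields}, arXiv:1805.04330.
\bibitem[Sa2]{Sawin2} W. Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, Algebra Number Theory 14 (2020).
\bibitem[Sc]{Schiffmann} O. Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. 183 (2016).
\bibitem[Shd]{Shahidi} F. Shahidi, \emph{Eisenstein series and automorphic $L$-functions}, AMS Colloq. Publ. 58, 2010.
\bibitem[Shk]{Shalika} J. Shalika, \emph{The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974).
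\bibitem[Shn]{Shintani} T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).
\bibitem[So]{Soshnikov} A. Soshnikov, \emph{Determinantal random point fields}, Russian Math. Surveys 55 (2000).
\bibitem[Wa]{Wang} V. Y. Wang, \emph{Notes on zeta ratio stabilization}, arXiv:2402.01214.
\bibitem[Yu]{Yu} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023); arXiv:1807.04659.
\end{thebibliography}

\end{document}
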